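\documentclass[12pt]{amsart}
\usepackage{amssymb}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem*{Mthm}{Main Theorem}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}
\def\C{\mathbb{C}}
\def\D{\mathbb{D}}
\def\CP{\mathbb{C}P}
\def\Ac{\mathcal{A}}
\def\eps{\varepsilon}
\DeclareMathOperator{\diam}{diam}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\area}{area}
\DeclareMathOperator{\Mod}{mod}

\title{Convergence and divergence of slow matings}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that the slow mating of two polynomials converges uniformly to their
geometric mating if the latter is weakly hyperbolic and is not a Latt\`es map
of type $(2,2,2,2)$. The degree is arbitrary, and parabolic points and
Collet--Eckmann critical orbits are allowed. We also find uncountably many
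pairs of quadratic polynomials, not in conjugate limbs, whose slow mating has
no limit.
\end{abstract}

\maketitle

\section{Introduction}

Let $P$ and $Q$ be monic polynomials of degree $d\ge2$ with connected filled
Julia sets $K_P$, $K_Q$ and B\"ottcher coordinates $\beta_P$, $\beta_Q$ tangent
to the identity at infinity. For $t>0$, glue the disks
$K_P\cup\{|\beta_P|<e^t\}$ and $K_Q\cup\{|\beta_Q|<e^t\}$ by identifying $z$
with $w$ whenever $\beta_P(z)\beta_Q(w)=e^t$. The result is a Riemann sphere
$S_t$ containing $K=K_P\sqcup K_Q$. The two polynomials define a holomorphic
map $f_t:S_t\to S_{dt}$. A choice of conformal isomorphisms
$\phi_t:S_t\to\CP^1$ turns it into a rational function
$$
R_t=\phi_{dt}\circ f_t\circ\phi_t^{-1}.
$$
This family is called the {\em slow mating}, or the {\em equipotential
gluing}, of $P$ and $Q$. Milnor \cite[\S7]{M} proposed the limit of $R_t$ as
$t\to0$ as a definition of mating. He did so in connection with the Quadratic
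Mating Conjecture, which concerns all pairs of quadratic polynomials that do
not lie in conjugate limbs of the Mandelbrot set. The problem is whether the
limit exists, and whether it is the mating in the usual sense.

Recall the usual definition. Suppose that $K_P$ and $K_Q$ are locally
connected, and write $\gamma_P(\theta)$, $\gamma_Q(\theta)$ for the landing
points of external rays. {\em Ray classes} are the classes of the equivalence
relation on $K$ generated by $\gamma_P(\theta)\sim\gamma_Q(-\theta)$. A
rational function $F$ of degree $d$ is a {\em geometric mating} of $P$ and $Q$
if there is a continuous semiconjugacy $\eta$ from $P\sqcup Q$ to $F$ that
maps $K$ onto $\CP^1$, is holomorphic in the interior of $K$, and has the ray
classes as its fibers. The annulus $S_t-K$ is foliated by rays, and $\eta$
extends to a continuous map $\eta_t:S_t\to\CP^1$ constant on each of them. We
require that orientation be preserved, i.e. that $\eta_t$ have degree one.

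\begin{Mthm}
Let $F$ be a geometric mating of $P$ and $Q$ that is weakly hyperbolic and not
exceptional. Fix three points of $K$ with distinct images under $\eta$, and
normalize $\phi_t$ so that $\phi_t=\eta$ at these points. Then
$$
\sup_{p\in S_t}\dist(\phi_t(p),\eta_t(p))\to0\quad\text{as }t\to0,
$$
and $R_t$ converge to $F$ uniformly on $\CP^1$.
\end{Mthm}

Here $F$ is called {\em exceptional} if its critical points are simple and its
postcritical set consists of four noncritical points. These are the Latt\`es
maps of type $(2,2,2,2)$. We call $F$ {\em weakly hyperbolic} if there are
$r>0$, $D\ge1$ and a subset $E$ of the Julia set $J$ of zero one-dimensional
Hausdorff measure with the following property. For $x\in J$, let $W_n(x)$ be
the component of $F^{-n}(B(F^{\circ n}(x),r))$ containing $x$, where $B(y,r)$
denotes a spherical disk. If $x\notin E$, then $F^{\circ n}$ has degree at most
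$D$ on $W_n(x)$ for infinitely many $n$. This is the definition of
Ha\"\i ssinsky \cite{H}, except that his set $E$ consists of the iterated
preimages of parabolic points. The class contains all geometrically finite
functions, all functions without recurrent critical points in $J$, and all
Collet--Eckmann functions without parabolic cycles, see \cite{H,PR1}. The Julia
set may be the whole sphere.

The parabolic case of the Main Theorem also shows that Milnor's limit need not
exist.

\begin{thm}
\label{T:div}
There are uncountably many pairs of quadratic polynomials $P$, $Q$ such that
$P$ has an irrationally indifferent fixed point, $Q$ lies in the $1/2$-limb of
the Mandelbrot set, and the slow mating diverges. Namely, $R_t$ have no uniform
limit as $t\to0$ for any choice of $\phi_t$ such that $\phi_t(p)$ is
continuous in $t$ for all $p\in K$.
\end{thm}

Slow matings have been studied in \cite{BEK,C,PM}. Ch\'eritat \cite[\S1.1]{C}
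asked about the convergence of the rational functions, of the Julia sets and of
the equatorial measures. He also raised the question of convergence without
local connectivity. For critically finite polynomials, slow mating is
Thurston's algorithm \cite{DH93} applied to the formal mating, and Thurston's
theorem gives the convergence of $R_t$ when there is no obstruction. Jung
\cite{J1} proved the convergence of the rational functions and of the
postcritical points for all non-exceptional critically finite quadratic
matings. Joint work of Ch\'eritat and Jung is announced in \cite{J2}. It
discusses the convergence of the Julia sets and shows divergence for certain
exceptional matings. We know of no earlier convergence theorem that allows
parabolic points or infinite critical orbits in the Julia set. Matings that are
not weakly hyperbolic, such as those with Siegel disks, are not covered by our
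result; see also Remark \ref{R:rigid}.

The proof does not use Teichm\"uller spaces. We look at the moments when the
moduli of finitely many annuli are smaller than they have ever been before. At
these moments, the uniformizing maps of the annuli have a holomorphic limit,
and this prevents the moduli from tending to zero. Two ingredients are adapted
from rigidity theory. One is the idea of Heinonen and Koskela \cite{HK} that
control along a sequence of scales at every point suffices for absolute
continuity; it was brought to dynamics in \cite{PR2,H}. The other is the
blow-up of a line field at a density point \cite{Mc,LM}. The pairs in Theorem
\ref{T:div} are close to those studied by Bl\'e and Valdez \cite{BV}. Its proof
exploits the discontinuity of mating discovered by Epstein (see \cite{J2}), and
resembles the construction of non-landing rays in \cite{So}.

\section{Collapsing the rays}
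\label{s:rays}

Distances and areas in $\CP^1$ are spherical. We write $A(x,\rho,\rho')$ for
the {\em round annulus} $B(x,\rho')-\overline{B}(x,\rho)$, and
$f_t^n:S_t\to S_{d^nt}$ for $f_{d^{n-1}t}\circ\dots\circ f_t$. The modulus of
$\{1<|w|<e^{2\pi m}\}$ is $m$.

\begin{prop}
\label{P:eta}
Let $F$ be a geometric mating of $P$ and $Q$. Then
$\eta_{dt}\circ f_t=F\circ\eta_t$, and the following hold.
\begin{enumerate}
\item Preimages of connected sets under $\eta_t$ are connected. Hence the
preimage of a Jordan domain is a topological disk, and the preimage of a round
annulus is an annulus of finite modulus.
\item The map $\eta$ takes the interior of $K$ conformally onto the Fatou set
of $F$, and $\eta(\partial K_P)=\eta(\partial K_Q)=J$.
\item If $B$ is a disk and $V$ is a component of $F^{-n}(B)$, then the map
$f_t^n:\eta_t^{-1}(V)\to\eta_{d^nt}^{-1}(B)$ is proper and has the same degree
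as $F^{\circ n}:V\to B$.
\item The critical points of $F$ are the $\eta$-images of the finite critical
points of $P$ and $Q$, counted with multiplicity.
\end{enumerate}
\end{prop}

\begin{proof}
The identity holds because $f_t$ takes rays to rays. Every fiber of $\eta_t$ is
a ray class together with its rays, hence is connected. Since $\eta_t$ is a
closed surjection, (1) follows.

Interior points of $K$ form one-point classes. Thus $\eta$ maps the interior of
$K$ conformally onto the complement of the continuum
$J'=\eta(\partial K_P)=\eta(\partial K_Q)$. By Liouville's theorem, $J'$ is not
a point. Both $J'$ and its complement are forward invariant, so $J\subseteq J'$
by Montel's theorem. An open set meeting $J'$ contains $\eta(\gamma_P(I))$ for
some interval $I$. Some iterated image of this open set covers $J'$, hence the
set meets $J$. This proves (2).

By (1), the set $\eta_t^{-1}(V)$ is a component of the preimage of
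$\eta_{d^nt}^{-1}(B)$ under $f_t^n$. Degrees of proper maps multiply, and the
maps $\eta_s$ have degree one over every domain. This proves (3).

Finally, let $F$ have local degree $e$ at $x$. Apply (3) with $n=1$ to a small
disk $B$ centered at $F(x)$ and to $V\ni x$. By the Riemann--Hurwitz formula,
the disk $\eta_t^{-1}(V)$ contains $e-1$ critical points of $f_t$. Shrinking
$B$, we get (4).
\end{proof}

Consider the homeomorphism $S_s\to S_t$ that is the identity on $K$, preserves
external angles and multiplies $\log|\beta_P|$ by $t/s$. It is quasiconformal
with dilatation $\max(s/t,t/s)$, see \cite[\S1.2]{C}, and carries $\eta_s$ to
$\eta_t$. So $\Mod\eta_t^{-1}(A)$ is continuous in $t$ for every round annulus
$A$. Given a finite collection $\Ac$ of round annuli, we can therefore define a
positive nondecreasing function on $(0,1]$ by
$$
m(t)=\min\{\Mod\eta_s^{-1}(A)\ :\ A\in\Ac,\ t\le s\le1\}.
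$$

Let $U\subseteq\CP^1$ be open, and let $t_k>0$. We say that maps
$g_k:\eta_{t_k}^{-1}(U)\to\CP^1$ {\em converge over $U$} to a continuous map
$g:U\to\CP^1$ if, for every compact set $X\subseteq U$, the supremum of
$\dist(g_k,g\circ\eta_{t_k})$ on $\eta_{t_k}^{-1}(X)$ tends to zero. We will
deduce the Main Theorem from a compactness statement.

\begin{thm}
\label{T:compact}
Let $F$ be as in the Main Theorem. Then $\Ac$ can be chosen so that the
following holds. Let $t_k\to0$, let $U\subseteq\CP^1$ be a domain, and let
$g_k:\eta_{t_k}^{-1}(U)\to\CP^1$ be univalent maps. Suppose that there are
$C,\delta>0$ such that, for all $k$,
\begin{enumerate}
\item[(a)] the area of the image of $g_k$ is at most $C\,m(t_k)$;
\item[(b)] for every disk $B\subseteq U$ of radius less than $\delta$, the
complement of $g_k(\eta_{t_k}^{-1}(B))$ has diameter at least $\delta$.
\end{enumerate}
Then a subsequence of $g_k$ converges over $U$ to a holomorphic map.
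\end{thm}

\begin{proof}[Proof of the Main Theorem assuming Theorem \ref{T:compact}]
We first show that $m$ is bounded away from zero. Otherwise there are
$A\in\Ac$ and $t_k\to0$ with $\Mod\eta_{t_k}^{-1}(A)=m(t_k)\to0$. Let $g_k$ map
$\eta_{t_k}^{-1}(A)$ conformally onto the ring $\{1<|w|<e^{2\pi m(t_k)}\}$.
This ring has area $O(m(t_k))$ and omits $0$ and $\infty$. Hence a subsequence
of $g_k$ converges over $A$ to a holomorphic map $g$. The values of $g$ lie in
the unit circle, so $g$ is constant. Now take a circle $\sigma\subset A$
separating the boundary components of $A$. The set $\eta_{t_k}^{-1}(\sigma)$
separates the two ends of $\eta_{t_k}^{-1}(A)$, so its image under $g_k$ meets
every radial segment of the ring. These images cannot converge to a point, a
contradiction.

Now take any sequence $t_k\to0$, and set $U=\CP^1$, $g_k=\phi_{t_k}$. Condition
(a) holds by the previous paragraph. Condition (b) holds because the preimage
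of a small disk omits two of the three normalization points. Thus a subsequence
converges over $\CP^1$ to a rational function $g$. For large $k$ in this
subsequence, $g\circ\eta_{t_k}$ is homotopic to $\phi_{t_k}$, so $g$ has degree
one. It fixes three points, hence is the identity. This proves the first
assertion. The second follows by comparing the identities
$R_t\circ\phi_t=\phi_{dt}\circ f_t$ and $F\circ\eta_t=\eta_{dt}\circ f_t$.
\end{proof}

Let us record some consequences. In the setting of the Main Theorem, both
$\phi_t(\partial K_P)$ and $\phi_t(\partial K_Q)$ converge to $J$ in the
Hausdorff metric. The $\phi_t$-images of the equators $|\beta_P|=e^{t/2}$,
parameterized by angle, converge uniformly to $\eta\circ\gamma_P$. So the
angular probability measures $\mu_t$ on these curves converge to a measure
$\mu$ on $J$. From $R_t^*\mu_{dt}=d\cdot\mu_t$ we get $F^*\mu=d\cdot\mu$, hence
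$\mu$ is the measure of maximal entropy \cite{L}. These are the three kinds of
convergence asked for in \cite{C}.

A rational function is {\em geometrically finite} if all critical points in its
Julia set have finite orbits.

\begin{cor}
\label{C:gf}
Let $P$ and $Q$ be geometrically finite quadratic polynomials with connected
Julia sets, not in conjugate limbs. Then they have a geometric mating $F$, and
the conclusion of the Main Theorem holds unless $F$ is exceptional.
\end{cor}

\begin{proof}
The existence of $F$ is a theorem of Ha\"\i ssinsky and Tan \cite{HT}, which
extends that of Rees, Shishikura and Tan \cite{Sh}. By Proposition \ref{P:eta},
the function $F$ is geometrically finite. The closure of its postcritical set
meets $J$ in a finite forward invariant set $X$, whose cycles are repelling or
parabolic. Hence $X$ has a neighborhood such that every orbit in $J$ missing $X$
lies outside of it infinitely often. Points of $J$ outside of this neighborhood
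are at a definite distance from the postcritical set. Thus $F$ is weakly
hyperbolic, with $D=1$ and $E=\bigcup_n F^{-n}(X)$.
\end{proof}

\begin{rem}
\label{R:rigid}
Let $P$ and $P'$ be monic polynomials of degree $d$ whose Julia sets are
dendrites with the same landing pattern of rays. Then $P'$ is a geometric mating
of $P$ and $Q(z)=z^d$. For this pair, $S_t$ is the dynamical sphere of $P$, and
$f_t=P$. The conclusion of the Main Theorem then implies that $P$ and $P'$ are
conformally conjugate. So a version of the theorem without weak hyperbolicity
would contain the combinatorial rigidity of all such polynomials.
\end{rem}

\section{Divergent slow matings}
\label{s:div}

Here we derive Theorem \ref{T:div} from Corollary \ref{C:gf}. All polynomials
in this section have the form $z^2+c$. We use three known facts.
\begin{itemize}
\item For every rational $p/q\in(0,1)$, angle doubling has a unique cycle
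$0<\theta_1<\dots<\theta_q<1$ of rotation number $p/q$. Set
$a_-=\theta_q-1/2$ and $a_+=\theta_1$. There is a continuous nondecreasing
surjection $[0,1/2]\to[0,1]$ whose fiber over each $p/q$ is $[a_-,a_+]$
\cite{BS}.
\item If $P$ has a fixed point $\alpha$ of multiplier $e^{2\pi ip/q}$, then the
rays $\theta_1,\dots,\theta_q$ land at $\alpha$. If $\theta$ is strictly
preperiodic, then the parameter ray of angle $\theta$ lands at a Misiurewicz
parameter $c(\theta)$, and the ray $\theta$ of $z^2+c(\theta)$ lands at the
critical value \cite{DH84}.
\item The impression of this parameter ray is a single point \cite{Sch}. In
particular, $c(\theta)$ is continuous on the set of strictly preperiodic
angles.
\end{itemize}

Take $p/q\in(1/4,1/3)$ and a sign $\pm$, and set $\theta=1/2-a_\pm/4$. The
angle $-2\theta=a_\pm/2$ is eventually mapped to the cycle $\{\theta_i\}$. It
does not belong to this cycle, since $0<a_\pm/2<\theta_1$. Hence $\theta$ is
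strictly preperiodic. Let $P$ have a fixed point $\alpha$ of multiplier
$e^{2\pi ip/q}$, and let $Q(z)=z^2+c(\theta)$. We call $(P,Q)$ a {\em special
pair of sign $\pm$}. The fiber over $1/3$ is $[1/14,1/7]$, so $a_\pm<1/14$ and
$1/3<\theta<1/2$. Thus $Q$ lies in the $1/2$-limb. The mating of a special pair
has a nonempty Fatou set, hence is not exceptional, and Corollary \ref{C:gf}
gives convergence.

Let $Z\subset\C^2$ be the closure of the set of special pairs. If $p'/q'$
decreases to $p/q$, then both numbers $a_\pm(p'/q')$ tend to $a_+(p/q)$. If it
increases to $p/q$, then both tend to $a_-(p/q)$. So every special pair is a
limit of special pairs of either sign with other rotation numbers. It follows
that $Z$ is a perfect compact set, that special pairs of each sign are dense in
$Z$, and that the pairs with any given rational rotation number form a nowhere
dense subset of $Z$.

For $(P,Q)\in Z$, choose $\phi_t$ sending the critical points of $P$ and $Q$ to
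$0$ and $\infty$, respectively. This determines $\phi_t$ up to a factor. Neither
critical point is periodic, so
$$
\chi(t)=\frac{\phi_t(Q^{\circ3}(0))}{\phi_t(Q^{\circ4}(0))},\qquad
\xi(t)=\frac{\phi_t(P(0))}{\phi_t(Q(0))}
$$
are well-defined nonzero numbers. For fixed $t$, they are continuous functions
on $Z$. Indeed, B\"ottcher coordinates depend continuously on the polynomial.
Hence the spheres $S_t$ of nearby pairs are related by quasiconformal maps with
dilatation close to $1$ that match the B\"ottcher coordinates near the equator
and are the identity near $K$.

\begin{lem}
\label{L:special}
For a special pair of sign $\pm$, we have $\chi(t)\to\pm1$ and
$\liminf|\xi(t)|\ge1/100$ as $t\to0$.
\end{lem}

\begin{proof}
By Proposition \ref{P:eta}, the map $\eta$ takes the critical points of $P$ and
$Q$ to the two critical points of $F$. The point $\eta(\alpha)$ is a fixed point
in $J$, so it is not critical. Place these three points at $0$, $\infty$, $1$,
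and use them to normalize $\phi_t$. The map $z\mapsto-z$ in both dynamical
planes defines a conformal involution of $S_t$ fixing the critical points. Hence
$\phi_t(-\alpha)=-1$, and in the limit $\eta(-\alpha)=-1$. The point
$Q^{\circ3}(0)=\gamma_Q(-a_\pm)$ is ray equivalent to
$\gamma_P(a_\pm)=\pm\alpha$, and $Q^{\circ4}(0)$ is ray equivalent to $\alpha$.
Therefore, $\chi(t)\to\pm1$.

The critical values of $F$ are distinct, so $\xi(t)$ tends to
$\xi=F(0)/F(\infty)\in\CP^1$. By Proposition \ref{P:eta}(2), the function $F$
has no attracting fixed point. In particular, $F(0)\ne0$ and
$F(\infty)\ne\infty$. Suppose that $|\xi|<1/100$. Then both critical values are
finite and nonzero, and $F$ is linearly conjugate to
$$
z\mapsto v\,\frac{z^2+\xi}{z^2+1}.
$$
If $|v|\ge3$, this map takes the closed disk $|z|\ge2$ into its interior. If
$|v|\le3$, it does the same with the disk $|z|\le1/10$. In both cases there is
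an attracting fixed point, a contradiction.
\end{proof}

\begin{proof}[Proof of Theorem \ref{T:div}]
Let $O_n^\pm$ be the set of pairs in $Z$ for which there is $t<1/n$ with
$|\chi(t)\mp1|<1/2$ and $|\xi(t)|>1/200$. These sets are open, and they are
dense by Lemma \ref{L:special}. By Baire's theorem, uncountably many pairs lie
in all $O_n^\pm$ and have an irrational rotation number. Take such a pair, and
suppose that $R_t$ converge uniformly to some $F$ for a continuous choice of
$\phi_t$.

The function $F$ is quadratic. The two critical points of $R_t$ depend
continuously on $t$, so they converge to the two critical points of $F$.
Composing $\phi_t$ with a convergent family of M\"obius maps, we may assume that
they are $0$ and $\infty$, as above. Then
$$
\phi_t(Q^{\circ n}(0))=R_{t/2}\circ\dots\circ R_{t/2^n}(\infty)\to
F^{\circ n}(\infty),
$$
and similarly $\phi_t(P(0))\to F(0)$. Thus $\xi(t)\to F(0)/F(\infty)$. This
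limit is not zero, so neither $0$ nor $\infty$ is fixed by $F$. The points
$F^{\circ3}(\infty)$ and $F^{\circ4}(\infty)$ are then not both $0$ and not both
$\infty$. Hence $\chi(t)$ has a limit in $\CP^1$, which contradicts the choice
of the pair.
\end{proof}

\section{Small annuli}
\label{s:annuli}

We now begin the proof of Theorem \ref{T:compact}, which occupies the rest of
the paper. Let $r$, $D$ and $E$ be as in the definition of weak hyperbolicity.
For $x\in J$, call $n$ a {\em good time} if $F^{\circ n}$ has degree at most $D$
on $W_n(x)$. We will decrease $r$ while keeping the same good times.

The Shrinking Lemma \cite[\S11.1]{LM} says the following. Let $B$ be a disk
meeting $J$, and $B'$ a disk compactly contained in $B$. Consider the components
of $F^{-n}(B')$ that lie in components of $F^{-n}(B)$ of degree at most $D$.
Their diameters tend to zero uniformly as $n\to\infty$.

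Cover $J$ by finitely many disks $B(a,r/4)$ with $a\in J$, and apply this to
$B=B(a,3r/4)$, $B'=B(a,r/2)$. After $r$ is replaced with $r/4$, the diameter of
$W_n(x)$ tends to zero along good times, uniformly in $x$. Decreasing $r$
further, we arrange that $W_n(x)$ contain at most one critical value of $F$ for
every good time $n\ge0$. If $n$ is good for $x$, then $n-1$ is good for $F(x)$.
By induction, $W_n(x)$ is simply connected for all good times.

Fix this $r$ and a finite set $Y$ such that the disks $B(a,r/8)$, $a\in Y$,
cover the sphere. Set
$$
\Ac=\{A(a,r/4,r/2)\ :\ a\in Y\}.
$$

\begin{lem}
\label{L:zoom}
There is $L>1$ such that every $x\in J-E$ has the following properties.
\begin{enumerate}
\item For arbitrarily small $\rho>0$, there are $n$, $a\in Y$ and a component
$V$ of $F^{-n}(B(a,r/2))$ of degree at most $D$ such that
$$
\overline B(x,\rho)\subset V\cap F^{-n}(B(a,r/4)),\qquad
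\overline V\subset B(x,L\rho).
$$
\item Rotate the sphere so that $x=0$. There are a disk $B$, numbers
$\rho_j\to0$ and branches $\psi_j$ of $F^{-n_j}$ such that $\psi_j/\rho_j$
converge uniformly on a neighborhood of $\overline B$ to a bounded univalent
map. If $J\ne\CP^1$, then $B$ can be chosen in the Fatou set.
\end{enumerate}
\end{lem}

\begin{proof}
Assume that $x=0$. Let $n_j\to\infty$ be good times, and set
$y_j=F^{\circ n_j}(x)$. Take conformal maps $h_j:\D\to W_{n_j}(x)$ with
$h_j(0)=0$. Then $\rho_j=|h_j'(0)|\to0$. Identify $B(y_j,r)$ with $\D$ by a
rotation of the sphere and a dilation. Then $b_j=F^{\circ n_j}\circ h_j$ becomes
a Blaschke product of degree at most $D$ fixing $0$. The disks $B(y_j,r/8)$ and
$B(y_j,3r/4)$ become $\{|w|<s_1\}$ and $\{|w|<s_2\}$, where $s_1<s_2<1$ depend
only on $r$.

Choose $a\in Y$ with $\dist(a,y_j)<r/8$, and let $V$ be the component of
$F^{-n_j}(B(a,r/2))$ containing $x$. By the Schwarz lemma, $h_j(\{|w|<s_1\})$
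lies in $V\cap F^{-n_j}(B(a,r/4))$. On $h_j^{-1}(V)$ we have $|b_j|<s_2$, so at
each point of this set some factor of $b_j$ has absolute value less than
$s_2^{1/D}$. Thus $h_j^{-1}(V)$ is covered by $D$ hyperbolic disks of bounded
radius. Being connected, it lies in $\{|w|<s_3\}$, where $s_3<1$ depends only on
$r$ and $D$. The Koebe distortion theorem now gives (1), with $\rho$ a fixed
multiple of $\rho_j$.

Pass to a subsequence such that the rotations used above converge,
$h_j/\rho_j$ converge to a univalent map, and every factor of $b_j$ converges to
a Blaschke factor or to a unimodular constant. The factor $w$ persists, so the
limit of $b_j$ is not constant. Therefore, $F^{\circ n_j}(\rho_jz)$ converge on
$\{|z|<1/4\}$ to a nonconstant holomorphic map. Inverting it near a noncritical
point gives (2). If $J\ne\CP^1$, then $J$ is nowhere dense, and we can choose
this point so that its image is not in $J$.
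\end{proof}

If $J\ne\CP^1$, then (2) shows that no point of $J-E$ is a density point of $J$.
Hence $J$ either is the whole sphere or has zero area.

The next proposition is the reason for including all times $s\in[t,1]$ in the
definition of $m(t)$.

\begin{prop}
\label{P:mod}
If $L$ is large enough, then every $x\in\CP^1-E$ has arbitrarily small radii
$\rho$ such that
$$
\Mod\eta_t^{-1}(A(x,\rho,L\rho))\ge m(t)/L
$$
for all sufficiently small $t$ (depending on $x$ and $\rho$).
\end{prop}

We will call such radii {\em good}.

\begin{proof}
If $x\notin J$ and $\rho$ is small, then $\eta_t$ is conformal over
$B(x,L\rho)$. The modulus is then at least $(\log L)/2\pi$, which exceeds
$m(1)/L\ge m(t)/L$ for large $L$.

If $x\in J-E$, take $\rho$, $n$, $a$ and $V$ from Lemma \ref{L:zoom}(1), and let
$t\le d^{-n}$. The annulus $A'=\eta_{d^nt}^{-1}(A(a,r/4,r/2))$ has modulus at
least $m(t)$. Equip it with the flat metric of height one, extended by zero
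outside of $A'$. The area of this metric is at most $1/m(t)$. Pull it back to
$\eta_t^{-1}(V)$ by $f_t^n$, and again extend by zero. By Proposition
\ref{P:eta}(3), the new metric has area at most $D/m(t)$.

A curve crossing $\eta_t^{-1}(A(x,\rho,L\rho))$ from the inside starts over
$V\cap F^{-n}(B(a,r/4))$ and later leaves $\eta_t^{-1}(V)$. Up to the moment of
exit, its image under $f_t^n$ crosses $A'$. So the curve has length at least
one, and the modulus is at least $m(t)/D$. It remains to take $L\ge D$.
\end{proof}

\section{The limit map}
\label{s:limit}

Let $U$, $t_k$ and $g_k$ be as in Theorem \ref{T:compact}, and write $\eta_k$
for $\eta_{t_k}$. The letter $C$ will stand for various constants independent of
$k$, $x$ and $\rho$. The goal of this section is

\begin{prop}
\label{P:limit}
A subsequence of $g_k$ converges over $U$ to a continuous map $g$ of the Sobolev
class $W^{1,2}_{loc}$.
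\end{prop}

We start with a form of the maximum principle. Let $B\subseteq U$ be a disk of
radius less than $\delta$, and $G$ a domain whose closure lies in
$\eta_k^{-1}(B)$. Then
\begin{equation}
\label{e:max}
\diam g_k(G)\le C\diam g_k(\partial G).
\end{equation}
Indeed, set $\eps=\diam g_k(\partial G)$. If $2\eps\ge\delta$, the inequality is
trivial. Otherwise, the boundary of $g_k(G)$ lies in a closed disk of radius
$\eps$. The complement of this disk is either contained in $g_k(G)$ or disjoint
from it, and the first case is excluded by (b).

Define measures $\nu_k$ on $\CP^1$ by
$$
\nu_k(X)=\frac{\area g_k(\eta_k^{-1}(X\cap U))}{m(t_k)}.
$$
Their masses are bounded by (a). Let $\Gamma_k\subseteq\CP^1\times\CP^1$ be the
closure of the set of pairs $(\eta_k(p),g_k(p))$. Pass to a subsequence such
that $\nu_k$ converge weakly to a finite measure $\nu$, and $\Gamma_k$ converge
in the Hausdorff metric to a compact set $\Gamma$. For $X\subseteq U$, let
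$\Gamma(X)$ be the set of all $w$ such that $(x,w)\in\Gamma$ for some $x\in X$.
The sets $\Gamma(x)$ are nonempty, because $\eta_k$ are onto. If $X$ is open,
then
\begin{equation}
\label{e:open}
\diam\Gamma(X)\le\liminf_{k\to\infty}\diam g_k(\eta_k^{-1}(X)).
\end{equation}

\begin{lem}
\label{L:osc}
For $x\in U-E$ and every sufficiently small good radius $\rho$,
$$
\bigl(\diam\Gamma(B(x,\rho))\bigr)^2\le
C\,\nu\bigl(\overline{A(x,\rho,L\rho)}\bigr).
$$
\end{lem}

\begin{proof}
Set $A=A(x,\rho,L\rho)$. By the length--area inequality and Proposition
\ref{P:mod}, for large $k$ the annulus $\eta_k^{-1}(A)$ contains a Jordan curve
$\sigma$ separating its ends such that
$$
(\mathrm{length}\;g_k(\sigma))^2\le
\frac{\area g_k(\eta_k^{-1}(A))}{\Mod\eta_k^{-1}(A)}\le L\,\nu_k(A).
$$
Apply \eqref{e:max} to the component of $S_{t_k}-\sigma$ containing
$\eta_k^{-1}(B(x,\rho))$. The lemma follows from \eqref{e:open} and the
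inequality $\limsup\nu_k(A)\le\nu(\overline A)$.
\end{proof}

The right-hand side in Lemma \ref{L:osc} tends to zero with $\rho$, since the
closed annulus does not contain $x$. Thus $\Gamma(x)$ is a single point $g(x)$
for every $x\in U-E$. The map $g$ is continuous on $U-E$ because $\Gamma$ is
compact. We view it as a bounded map to $\mathbb R^3$ defined almost everywhere
in $U$.

\begin{lem}
\label{L:sob}
The map $g$ belongs to $W^{1,2}_{loc}(U)$.
\end{lem}

\begin{proof}
We work in a small coordinate square, where the Euclidean and the spherical
metrics are comparable. Write $\Delta(x,\rho)$ for Euclidean disks. By Lemma
\ref{L:osc}, there is a constant $L'$ such that every $x\notin E$ in the square
has arbitrarily small radii $\rho$ with
\begin{equation}
\label{e:osc}
\bigl(\diam\Gamma(\Delta(x,\rho))\bigr)^2\le C\,\nu(\Delta(x,L'\rho)).
\end{equation}
Consider the maximal functions
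$$
M_\eps(z)=\sup_{0<\rho\le\eps}\rho^{-2}\,\nu(\Delta(z,\rho)).
$$
By the weak type Hardy--Littlewood inequality, $M_\eps^{1/2}$ is locally
integrable. As $\eps\to0$, the functions $M_\eps$ decrease to a function $M_0$.
Almost everywhere, $M_0$ is a constant multiple of the density of the absolutely
continuous part of $\nu$. In particular, $M_0$ is integrable.

Almost every horizontal line in the square misses $E$ and has the property that
$M_\eps^{1/2}$ is integrable on it for small $\eps$. Take a segment $[u,v]$ on
such a line. Cover it by finitely many intervals $I_i=(x_i-\rho_i,x_i+\rho_i)$,
where $x_i\in[u,v]$, the radii satisfy \eqref{e:osc}, and
$(L'+1)\rho_i\le\eps$. After discarding some intervals, no point lies in more
than two of them. For every $z\in I_i$, we have
$$
\nu(\Delta(x_i,L'\rho_i))\le(L'+1)^2\rho_i^2\,M_\eps(z).
$$
Hence $\diam g(I_i)\le C\int_{I_i}M_\eps^{1/2}$. Sum over $i$ and let
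$\eps\to0$. By dominated convergence,
$$
\dist(g(u),g(v))\le C\int_{[u,v]}M_0^{1/2}.
$$
The same holds for vertical lines. So $g$ is absolutely continuous on almost all
horizontal and vertical lines, and its partial derivatives are bounded by
$CM_0^{1/2}\in L^2$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{P:limit}]
Take any $x\in U$, and let $\sigma_\rho$ be the circle $\partial B(x,\rho)$. For
almost every small $\rho$, this circle misses $E$, so $g$ is continuous on it.
By Lemma \ref{L:sob}, for almost every small $\rho$ the map $g$ is absolutely
continuous on $\sigma_\rho$, and
$$
\frac{(\diam g(\sigma_\rho))^2}{\rho}\le C\int_{\sigma_\rho}|\nabla g|^2.
$$
The right-hand side is integrable in $\rho$. Hence there are arbitrarily small
circles $\sigma_\rho$ missing $E$ for which
$\Gamma(\sigma_\rho)=g(\sigma_\rho)$ has arbitrarily small diameter. The sets
$g_k(\eta_k^{-1}(\sigma_\rho))$ accumulate only on $\Gamma(\sigma_\rho)$. The
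boundary of the domain $G=\eta_k^{-1}(B(x,\rho))$ lies in
$\eta_k^{-1}(\sigma_\rho)$, so \eqref{e:max} and \eqref{e:open} give
$$
\diam\Gamma(B(x,\rho))\le C\diam g(\sigma_\rho).
$$
Thus $\Gamma(x)$ is a single point for every $x\in U$. The part of $\Gamma$ over
$U$ is therefore the graph of a continuous extension of $g$. Since
$\Gamma_k\to\Gamma$, the maps $g_k$ converge over $U$ to this extension.
\end{proof}

\section{Line fields}
\label{s:fields}

It remains to show that the map $g$ from Proposition \ref{P:limit} is
holomorphic. On the Fatou set this follows from Proposition \ref{P:eta}(2). If
$J$ has zero area, Weyl's lemma finishes the proof. So we assume from now on
that $J=\CP^1$.

\begin{lem}
\label{L:jac}
Let $B\subset\C$ be a disk, and let $s_k>0$. Suppose that holomorphic functions
$u_k:\eta_{s_k}^{-1}(B)\to\C$ converge over $B$ to a continuous function
$u:B\to\C$ of class $W^{1,2}_{loc}$. Then $|u_{\bar z}|\le|u_z|$ almost
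everywhere.
\end{lem}

\begin{proof}
For almost every $x$, the functions $(u(x+\rho z)-u(x))/\rho$ converge in
$W^{1,2}(\D)$, as $\rho\to0$, to the weak differential $T$ of $u$ at $x$, see
\cite[\S6.1]{EG}. By Fubini's theorem, along some sequence of radii they
converge in $W^{1,2}$ on a circle centered at $0$, hence uniformly on this
circle. Suppose that $\det T<0$. Then there is a small Euclidean disk $\Delta$
centered at $x$ such that
$$
|u(z)-u(x)-T(z-x)|<|T(z-x)|\quad\text{for }z\in\partial\Delta.
$$
Set $G=\eta_{s_k}^{-1}(\Delta)$. For large $k$, the linear homotopy between
$u_k-u(x)$ and $T\circ(\eta_{s_k}-x)$ does not vanish on $\partial G$. So these
two maps have the same degree on $G$ over $0$. The first degree is nonnegative,
since $u_k$ is holomorphic. The second is $-1$, since $\eta_{s_k}$ has degree
one. This contradiction shows that $\det T\ge0$.
\end{proof}

Let $X\subseteq U$ be the set where $g_{\bar z}\ne0$. By Lemma \ref{L:jac},
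applied in local charts, $g_z\ne0$ almost everywhere on $X$. The Beltrami
coefficient $\mu=g_{\bar z}/g_z$ thus defines a measurable line field
$\ell=(\mu/|\mu|)\,d\bar z/dz$ on $X$. We do not claim that $\ell$ is invariant
under $F$. The following weaker property will suffice.

\begin{lem}
\label{L:deck}
Let $\psi_1,\psi_2:B\to U$ be two branches of $F^{-n}$ on a disk $B$, with the
same $n$. Then $\psi_1^*\ell=\psi_2^*\ell$ almost everywhere on the set where
both are defined.
\end{lem}

\begin{proof}
Set $s_k=d^nt_k$. The domains $\psi_i(B)$ are components of $F^{-n}(B)$ of
degree one. By Proposition \ref{P:eta}(3), the map $f^n_{t_k}$ has conformal
inverse branches
$$
\psi_{i,k}:\eta_{s_k}^{-1}(B)\to\eta_{t_k}^{-1}(\psi_i(B)),\qquad
\eta_{t_k}\circ\psi_{i,k}=\psi_i\circ\eta_{s_k}.
$$
So the holomorphic maps $g_k\circ\psi_{i,k}$ converge over $B$ to
$u_i=g\circ\psi_i$. The statement is local; using charts in the target, we may
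assume that all these maps take values in $\C$.

Lemma \ref{L:jac} applies to $u_1+\lambda u_2$ for every $\lambda\in\C$. Use it
for a countable dense set of $\lambda$. By continuity in $\lambda$, at almost
every point we have
$$
|(u_1)_{\bar z}+\lambda(u_2)_{\bar z}|\le|(u_1)_z+\lambda(u_2)_z|
\quad\text{for all }\lambda\in\C.
$$
At a point where both line fields are defined, $(u_1)_z$ and $(u_2)_z$ are
nonzero. Choose $\lambda$ so that the right-hand side vanishes. Then so does the
left-hand side, hence $u_1$ and $u_2$ have the same Beltrami coefficient.
\end{proof}

\begin{proof}[Proof of Theorem \ref{T:compact}]
By Weyl's lemma, it suffices to show that $X$ has zero area. Suppose that it
does not. We will prove that $F$ is exceptional.

Take a density point $x\in X-E$ of $X$ at which $\ell$ is approximately
continuous. Let $B$ and $\psi_j$ be given by Lemma \ref{L:zoom}(2), and let
$\psi$ be the limit of $\psi_j/\rho_j$. For large $j$, we have
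$\psi_j(B)\subset U$. The line fields $\psi_j^*\ell$ are defined on subsets of
$B$ whose area tends to that of $B$. They converge in measure to a smooth line
field $\ell_0$ on $B$, namely, to the pullback under $\psi$ of the constant
field $\ell(x)$.

Since $J=\CP^1$, there is $N_0$ such that $F^{\circ N}(B)=\CP^1$ for all
$N\ge N_0$. Let $\chi_1,\chi_2:B'\to B$ be branches of $F^{-N}$ on a disk $B'$.
Apply Lemma \ref{L:deck} to $\psi_j\circ\chi_1$ and $\psi_j\circ\chi_2$, and let
$j\to\infty$. We get $\chi_1^*\ell_0=\chi_2^*\ell_0$. Therefore, for every
$N\ge N_0$, there is a smooth line field $\ell_N$ on the complement of the
critical values of $F^{\circ N}$ whose pullback under $F^{\circ N}|_B$ is
$\ell_0$. The field $F^*\ell_{N+1}$ has the same pullback, so
$F^*\ell_{N+1}=\ell_N$ outside of a finite set.

Let $i_N(y)\in\frac12\mathbb Z$ be the index of $\ell_N$ at $y$. Under pullback
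by a map of local degree $e$, the quantity $1-i$, where $i$ is the index, is
multiplied by $e$. Every $y$ has an $F^{\circ N}$-preimage in $B$, where
$\ell_0$ has index zero. Hence $e\,(1-i_N(y))=1$ for some integer $e\ge1$, and
$i_N(y)$ is $0$ or $1/2$. By the Poincar\'e--Hopf formula, the set $\Sigma_N$ of
points of index $1/2$ has exactly four elements. We also have
$$
1-i_N(y)=\deg_y(F)\cdot\bigl(1-i_{N+1}(F(y))\bigr).
$$
If $y\in\Sigma_N$, this forces $y$ to be noncritical and $F(y)\in\Sigma_{N+1}$.
If $y$ is critical, it forces $\deg_y(F)=2$ and $F(y)\in\Sigma_{N+1}$.

Thus all critical points are simple, and $F^{\circ n}(c)\in\Sigma_N$ whenever
$c$ is critical, $n\ge1$ and $N\ge N_0+n$. Every finite set of postcritical
points therefore lies in a single $\Sigma_N$. It follows that the number $q$ of
postcritical points is at most four, and that none of them is critical. The
preimage of the postcritical set contains this set and all $2d-2$ critical
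points. Counting with multiplicity, we get $dq\ge q+2(2d-2)$, so $q=4$. Hence
$F$ is exceptional, contrary to our assumption.
\end{proof}

\end{document}
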